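# Optimizers of Riesz means among all open sets converge to a ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frank and Larson asked whether the open sets of unit measure that optimize a Riesz mean of Dirichlet or Neumann eigenvalues converge to a ball at high energy. They proved this when the optimization is restricted to convex sets or to disjoint unions of convex sets. We prove convergence in measure with no restriction on the sets. The result holds in every dimension, for both boundary conditions, and for a range of Riesz exponents that contains $[1,\infty)$ and extends below $1$. We also show that the Berezin–Li–Yau and Kröger inequalities hold on all open sets of finite measure for some exponent less than $1$.

## 1. Introduction

Let $d\ge2$ and let $\mathcal O$ be the class of open subsets of $\mathbb R^d$ of finite measure. Let $H_\Omega$ be the Dirichlet or the Neumann Laplacian, with form domain $H^1_0(\Omega)$ or $H^1(\Omega)$. Define the *deficit*
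$$D_\gamma(\Omega,\lambda)=\pm\Big(\operatorname{Tr}(H_\Omega-\lambda)_-^\gamma-L_{\gamma,d}|\Omega|\lambda^{\gamma+d/2}\Big),\qquad L_{\gamma,d}=\int(1-|\xi|^2)_+^\gamma\frac{d\xi}{(2\pi)^d},$$
with the upper sign for Neumann and the lower sign for Dirichlet. For $\gamma=0$ the trace is $N_\Omega(\lambda)=\dim\operatorname{ran}1_{[0,\lambda)}(H_\Omega)$. Neumann traces may equal $+\infty$.

Maximizing the Dirichlet Riesz mean, or minimizing the Neumann one, under the constraint $|\Omega|=1$ means minimizing $D_\gamma$. Given $\lambda_j\to\infty$, we call sets $\Omega_j\in\mathcal O$ of measure one *almost optimal* if
$$D_\gamma(\Omega_j,\lambda_j)=\inf_{\Omega\in\mathcal O,\ |\Omega|=1}D_\gamma(\Omega,\lambda_j)+o\big(\lambda_j^{\gamma+(d-1)/2}\big).$$
Throughout, $B$ is a ball of measure one.

### Previous results

The Berezin–Li–Yau and Kröger inequalities state that $D_\gamma\ge0$ on $\mathcal O$ for $\gamma\ge1$; see [FLW]. Pólya's conjecture is the case $\gamma=0$. Let $\gamma_d^{\rm cvx}$ be the least exponent for which $D_\gamma\ge0$ on convex sets. Frank and Larson [FL3] proved that $\gamma_d^{\rm cvx}<1$.

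Building on [La, FL1, FL2], they proved convergence to a ball in two restricted classes [FL3, FL4]:

- among convex sets, for $\gamma>(\gamma_{d-1}^{\rm cvx}-\frac12)_+$;
- among disjoint unions of convex sets, for $\gamma>\gamma_d^{\rm cvx}$, and in particular for $\gamma\ge1$.

Tang and Wang [TW1, TW2] recently proved Pólya's conjecture for bounded simply connected planar domains (Lipschitz in the Neumann case). This gives $\gamma_2^{\rm cvx}=0$. The first result therefore holds for all $\gamma>0$ when $d\le3$, and the second when $d=2$.

The question for all open sets is stated as open in [FL2, FL4]. For the related problem of minimizing the sum of the first $k$ Dirichlet eigenvalues, Freitas [Fr] found the leading term of the minimum. Convergence of the minimizers to a ball is recorded as a conjecture by Baur [Ba].

### New results

For each boundary condition put
$$\gamma_*=\inf\{\gamma\ge0:\ D_\gamma(\Omega,\lambda)\ge0\text{ for all }\Omega\in\mathcal O,\ \lambda>0\}.$$

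**Theorem 1.** *For both boundary conditions, $\gamma_*<1$. More precisely, there are $\gamma_0<1$ and $c,c'>0$, depending only on $d$, such that for $\gamma_0\le\gamma\le1$, $\Omega\in\mathcal O$ and $\lambda>0$,*
$$D_\gamma(\Omega,\lambda)\ \ge\ c\,\lambda^{\gamma+d/2}\sup_{|y|\le\lambda^{-1/2}}|\Omega\triangle(\Omega+y)|\ \ge\ \frac{c'\,|\Omega|\lambda^{\gamma+d/2}}{1+|\Omega|^{1/d}\lambda^{1/2}}.$$

The remainder has the order of the second Weyl term of a ball, so its order is optimal. For $\gamma=1$, the best volume-only relative gains that I know of were exponentially small [FLP], or of order $k^{-2/d}$ for the sum of $k$ Dirichlet eigenvalues [WX]. Theorem 1 corresponds to the order $k^{-1/d}$.

**Theorem 2.** *Let $\gamma>\gamma_*$; in particular, every $\gamma\ge1$ is allowed. For both boundary conditions:*

(a) *Every almost optimal sequence satisfies $|(\Omega_j-x_j)\triangle B|\to0$ for suitable $x_j\in\mathbb R^d$.*

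(b) *There is $\sigma\in(0,\frac14L_{\gamma,d-1}]$ such that, as $\lambda\to\infty$,*
$$\inf_{\Omega\in\mathcal O,\ |\Omega|=1}D_\gamma(\Omega,\lambda)=\big(\sigma\operatorname{Per}(B)+o(1)\big)\lambda^{\gamma+(d-1)/2}.$$

(c) *In the Dirichlet case with $\gamma\ge3/2$, we have $\sigma=\frac14L_{\gamma,d-1}$. Thus the ball is optimal to second order among all open sets.*

Convergence in measure cannot be replaced by the complementary Hausdorff convergence of [FL4], because deleting finitely many points does not change the spectrum.

**Corollary 3.** *Let $S_k(\Omega)$ be the sum of the first $k$ min-max values of $H_\Omega$. Among open sets of measure one, let $\Omega_k$ minimize $S_k$ (Dirichlet) or maximize it (Neumann), up to an error $o(k^{1+1/d})$. Then $\Omega_k\to B$ in measure, up to translations.*

The threshold $\gamma_*$ is sharp in the following sense.

**Proposition 4.** *Let $\gamma>0$, and suppose that $D_\gamma(\omega,1)<0$ for some bounded open set $\omega$. In the Dirichlet case this holds whenever $0<\gamma<\gamma_*$. Then no almost optimal sequence converges in measure, even after translations.*

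If Pólya's conjecture holds on $\mathcal O$, Theorem 2 covers every $\gamma>0$. We do not determine $\gamma_*$, and we do not determine $\sigma$ outside case (c).

### Method

A microscopically rough boundary might have a smaller deficit per unit area than a flat one. We do not need to exclude this. Instead we show that a macroscopically flat piece of boundary can be cut out, and that copies of it can be used to coat a large polytope close to a ball. No piece of boundary can therefore beat the optimal cost per unit area, and the isoperimetric inequality finishes the proof.

We use two standard devices from $\Gamma$-convergence: De Giorgi's choice of a good slice, and the blow-up method of [FM]. The exact remainders that start Section 2 are also the starting point of [FLP]. Controlling a Szegő-type remainder by an off-diagonal block, as in Lemma 6, is in the spirit of [LS].

We will often use scaling and the Aizenman–Lieb identity. For $\gamma>\gamma'\ge0$,
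$$D_\gamma(\Omega,\lambda)=\lambda^\gamma D_\gamma(\sqrt\lambda\,\Omega,1),\qquad D_\gamma(\Omega,\lambda)=c_{\gamma,\gamma'}\int_0^\lambda(\lambda-\mu)^{\gamma-\gamma'-1}D_{\gamma'}(\Omega,\mu)\,d\mu,\tag{1}$$
where $c_{\gamma,\gamma'}>0$ and $c_{\gamma,0}=\gamma$. In particular, $D_\gamma\ge0$ for all $\gamma>\gamma_*$.

## 2. Proof of Theorem 1

Let $\chi=1_\Omega$ and $\mathcal P(\Omega)=\sup_{|y|\le1}|\Omega\triangle(\Omega+y)|$. By the triangle inequality,
$$|\Omega\triangle(\Omega+y)|\le(1+|y|)\,\mathcal P(\Omega).\tag{2}$$
Since $\int|\Omega\cap(\Omega+y)|\,dy=|\Omega|^2$, the centred ball of measure $2|\Omega|$ contains a point $y$ with $|\Omega\triangle(\Omega+y)|\ge|\Omega|$. Hence
$$\mathcal P(\Omega)\ge c\,|\Omega|/(1+|\Omega|^{1/d}).\tag{3}$$
In this section, functions of $\xi$ act as Fourier multipliers and constants depend only on $d$.

**Lemma 5.** $D_1(\Omega,1)\ge c\,\mathcal P(\Omega)$.

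*Proof.* Write $D=D_1(\Omega,1)$ and assume that it is finite. In each case we find an operator with Fourier kernel $(2\pi)^{-d/2}M(\xi,\xi')\hat\chi(\xi-\xi')$ whose squared Hilbert–Schmidt norm is at most $2D$.

*Dirichlet.* Let $\Pi=1_{[0,1)}(H_\Omega)$, extended by zero, and let $a_\pm=(|\xi|^2-1)_\pm^{1/2}$. Then
$$L_{1,d}|\Omega|=\|a_-\chi\|_{HS}^2,\qquad \operatorname{Tr}(H_\Omega-1)_-=\|a_-\Pi\|_{HS}^2-\|a_+\Pi\|_{HS}^2.$$
Hence $D=\|a_-(\chi-\Pi)\|_{HS}^2+\|a_+\Pi\|_{HS}^2$. Put $b=\min(1,a_+)$. Splitting $\chi=(\chi-\Pi)+\Pi$ gives $\|a_-\chi b\|_{HS}^2\le2D$. Here $M=a_-(\xi)b(\xi')$.

*Neumann.* Let $T_\pm u=(H_\Omega-1)_\pm^{1/2}(u|_\Omega)$ and $e_\xi(x)=(2\pi)^{-d/2}e^{i\xi\cdot x}$. Then
$$\operatorname{Tr}(H_\Omega-1)_-=\int\|T_-e_\xi\|^2d\xi,\qquad \|T_-e_\xi\|^2-\|T_+e_\xi\|^2=(2\pi)^{-d}|\Omega|(1-|\xi|^2).$$
Hence
$$D=\int_{|\xi|<1}\|T_+e_\xi\|^2d\xi+\int_{|\xi|>1}\|T_-e_\xi\|^2d\xi .$$
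Put $a=1_{|\xi|<1}$ and $b=|\xi|^{-1}1_{|\xi|>1}$. Then $\|T_+a\|_{HS}^2+\|T_-b\|_{HS}^2\le D$, while $\|T_+b\|\le1$ and $\|T_-a\|\le1$. The required operator is $(T_+a)^*T_+b-(T_-a)^*T_-b$, for which $M=a(\xi)(\xi\cdot\xi'-1)b(\xi')$.

Now fix $k\ne0$ and let $m=\min(|k|,1)$. The set
$$\{\xi:\ 1-m/4<|\xi|^2<1-m/8,\ \ \xi\cdot k\ge|k|/2\}$$
has measure at least $cm$. On it, $|\xi+k|^2-1\ge m/2$ and $\xi\cdot(\xi+k)-1\ge|k|/4$. Thus $M(\xi,\xi+k)\ge m/8$ in both cases, and
$$D\ge c\int\min(|k|,1)^3|\hat\chi(k)|^2dk.$$
Since $\chi$ takes only the values $0$ and $1$,
$$|\chi(x+y)-\chi(x)|\le|\chi(x+y)-2\chi(x)+\chi(x-y)|.$$
For $|y|\le1$, Plancherel's theorem now gives $|\Omega\triangle(\Omega+y)|\le16\int\min(|k|,1)^4|\hat\chi|^2dk\le CD$. ∎

**Lemma 6.** *For $0\le\mu_1<\mu_2\le1$,*
$$\int_{\mu_1}^{\mu_2}D_0(\Omega,\mu)\,d\mu\ge-C\,\mathcal P(\Omega)\sqrt{\mu_2-\mu_1}.$$

*Proof.* The formula $\langle g,(H+1)^{-1}g\rangle=\sup_u(2\operatorname{Re}\langle g,u\rangle-\|u\|_{H^1}^2)$ gives, on $L^2(\Omega)$,
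$$(H_\Omega^{\rm D}+1)^{-1}\le\chi(1+|\xi|^2)^{-1}\chi\le(H_\Omega^{\rm N}+1)^{-1}.$$
Let $c_0=1/10$ in the Dirichlet case and $c_0=0$ in the Neumann case. Choose a real radial $b\in C_c^\infty(\mathbb R^d)$ such that $a=b^2$ satisfies:

- $a+c_0=(1+|\xi|^2)^{-1}$ for $|\xi|\le2$, and $a+c_0\le1/4$ for $|\xi|\ge2$;
- everywhere, $a+c_0\ge(1+|\xi|^2)^{-1}$ in the Dirichlet case and $a\le(1+|\xi|^2)^{-1}$ in the Neumann case.

The trace class operator $K=b\chi b$ has the same nonzero eigenvalues as $\chi a\chi$. Define $\eta\in L^1(0,\infty)$ by
$$\eta(s)=\#\{\text{eigenvalues of }K\text{ above }s\}-(2\pi)^{-d}|\Omega|\,|\{a>s\}|.$$
For $0\le\mu\le1$, the min-max principle gives
$$D_0(\Omega,\mu)\ge\pm\,\eta\big((1+\mu)^{-1}-c_0\big),$$
with the sign as in the definition of $D_0$. After a change of variables and an integration by parts, it suffices to prove
$$\Big|\int_{s_1}^{s_2}\eta\Big|\le C\,\mathcal P(\Omega)\sqrt{s_2-s_1}\qquad\text{for }[s_1,s_2]\subset J:=[\tfrac12-c_0,1-c_0].\tag{4}$$

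Let $\Phi(z)=\int_0^\infty\eta(s)(s-z)^{-1}ds$, where $\operatorname{Re}z\in J$ and $y=\operatorname{Im}z>0$. Since $\operatorname{Tr}K(a-z)^{-1}=(2\pi)^{-d}|\Omega|\int a/(a-z)\,d\xi$, we have
$$-z\Phi'(z)=\operatorname{Tr}K\big[(K-z)^{-1}-(a-z)^{-1}\big]=\operatorname{Tr}\big[(K-z)^{-1}K(a-K)(a-z)^{-1}\big].$$
Let $b_x$ be the convolution kernel of $b$, translated to $x$. Then $K=\int_\Omega|b_x\rangle\langle b_x|\,dx$ and $a-K=\int_{\Omega^c}|b_x\rangle\langle b_x|\,dx$. Therefore
$$K(a-K)=\int_\Omega\int_{\Omega^c}\langle b_x,b_{x'}\rangle\,|b_x\rangle\langle b_{x'}|\,dx'dx.$$
The coefficient $\langle b_x,b_{x'}\rangle$ is a Schwartz function of $x-x'$. By (2), its absolute value has integral at most $C\mathcal P(\Omega)$ over $\Omega\times\Omega^c$.

We have $\|(K-z)^{-1}b_x\|\le C/y$, and
$$\|(a-\bar z)^{-1}b_{x'}\|^2=(2\pi)^{-d}\int\frac{a\,d\xi}{|a-z|^2}\le\frac Cy .$$
Indeed, since $d\ge2$, the image under $a$ of Lebesgue measure on $\{|\xi|\le2\}$ has bounded density. For $|\xi|\ge2$ we have $|a-z|^2\ge\frac1{16}+y^2$.

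It follows that $|\Phi'(z)|\le C\mathcal P(\Omega)y^{-3/2}$. Integrating down from $y=\infty$ gives $|\Phi(z)|\le C\mathcal P(\Omega)y^{-1/2}$. Finally,
$$\pi\int_{s_1}^{s_2}\eta=\lim_{y\downarrow0}\operatorname{Im}\int_{s_1}^{s_2}\Phi(s+iy)\,ds .$$
Replace the segment by the other three sides of the square above it. This yields (4). ∎

*Proof of Theorem 1.* By scaling, take $\lambda=1$. For $\frac12<\gamma\le1$ we have $(1-\mu)^{\gamma-1}=1+(1-\gamma)\int_{1-\mu}^1t^{\gamma-2}dt$. By (1) and the two lemmas,
$$\frac{D_\gamma(\Omega,1)}\gamma=D_1(\Omega,1)+(1-\gamma)\int_0^1t^{\gamma-2}\int_{1-t}^1D_0(\Omega,\mu)\,d\mu\,dt\ge\Big(c-C\frac{1-\gamma}{\gamma-1/2}\Big)\mathcal P(\Omega).$$
Take $\gamma_0$ close to $1$ and use (3). ∎

## 3. The local deficit

Let $0<\mu\le1$ and suppose $N_\Omega(\mu)<\infty$. Let $u_k$ be real orthonormal eigenfunctions with eigenvalues $\mu_k$. We extend $u_k$ and $\nabla u_k$ by zero, and put
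$$\rho_\Omega^\mu=\sum_{\mu_k<\mu}u_k^2,\qquad e_\Omega^\mu=\sum_k(\mu-\mu_k)_+u_k^2,\qquad E_\mu(\Omega,\varphi)=\pm\int_\Omega\varphi\,\big(e_\Omega^\mu-L_{1,d}\mu^{1+d/2}\big).$$
The sign is as before, so $E_\mu(\Omega,1)=D_1(\Omega,\mu)\ge0$.

Write $q_\Omega[w]=\int_\Omega(|\nabla w|^2-\mu|w|^2)$. If functions $w_i$ in the form domain satisfy $\sum|w_i\rangle\langle w_i|\le1$, then
$$-\sum_i q_\Omega[w_i]\le\operatorname{Tr}(H_\Omega-\mu)_-.\tag{5}$$
The sums may also be integrals. For bounded real Lipschitz $\theta$, the IMS formula reads
$$-\sum_{\mu_k<\mu}q_\Omega[\theta u_k]=\int\theta^2e_\Omega^\mu-\int|\nabla\theta|^2\rho_\Omega^\mu.\tag{6}$$

A *cutoff* is a function $\varphi:\mathbb R^d\to[0,1]$ such that $\sqrt\varphi$ and $\sqrt{1-\varphi}$ are Lipschitz. Set
$$I_\varphi=|\nabla\sqrt\varphi|^2+|\nabla\sqrt{1-\varphi}|^2,\qquad J(\Omega,\varphi)=\int_\Omega I_\varphi\,(1+\rho_\Omega^\mu).$$
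Products of cutoffs are cutoffs, and $I_{\varphi\psi}\le I_\varphi+I_\psi$. To see this, note that $\sqrt{1-\varphi\psi}$ is the length of the vector $(\sqrt{1-\varphi},\sqrt\varphi\sqrt{1-\psi})$.

**Lemma 7.** *Let $\varphi$ be a cutoff, and let $N_\Omega(\mu)$ and $N_{\Omega'}(\mu)$ be finite. With $C=C(d)$:*

(a) $E_\mu(\Omega,\varphi)\ge-CJ(\Omega,\varphi)$.

(b) *If $\operatorname{supp}\varphi$ is a compact subset of $\Omega$, then $|E_\mu(\Omega,\varphi)|\le CJ(\Omega,\varphi)$.*

(c) *If $\Omega$ and $\Omega'$ agree near $\operatorname{supp}\varphi$, then $|E_\mu(\Omega,\varphi)-E_\mu(\Omega',\varphi)|\le J(\Omega,\varphi)+J(\Omega',\varphi)$.*

(d) *$\rho^\mu_\Omega(x)\le C$ if $B_1(x)\subset\Omega$. In the Dirichlet case this holds for every $x$.*

*Proof.* Put $\theta=\sqrt\varphi$ and $\bar\theta=\sqrt{1-\varphi}$.

In the Dirichlet case, and in the situation of (b), we have $\theta u_k\in H^1(\mathbb R^d)$. Bessel's inequality gives $\sum_k|\widehat{\theta u_k}|^2\le(2\pi)^{-d}\int_\Omega\varphi$. By (6),
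$$\int\varphi\, e_\Omega^\mu\le L_{1,d}\mu^{1+d/2}\int_\Omega\varphi+J(\Omega,\varphi).$$
In the Neumann case, and in the situation of (b), apply (5) to the functions $\theta e_\xi$ with $|\xi|^2<\mu$, together with the $\bar\theta u_k$. This gives
$$\int\varphi\, e_\Omega^\mu\ge L_{1,d}\mu^{1+d/2}\int_\Omega\varphi-CJ(\Omega,\varphi).$$
These two bounds prove (a) and (b).

For (c), let $u_k'$ be the eigenfunctions of $\Omega'$. Apply (5) on $\Omega$ to the $\theta u_k'$ together with the $\bar\theta u_k$, and use (6). Then exchange the two sets.

For (d), every $u$ in the span of the $u_k$ with $\mu_k<\mu$ satisfies $\|\Delta^nu\|_{L^2(\Omega)}\le\|u\|_2$ for all $n$. Interior elliptic estimates give $|u(x)|\le C\|u\|_2$, which is the claim. In the Dirichlet case, domination by the free heat kernel gives $\rho_\Omega^\mu\le e\,(4\pi)^{-d/2}$. ∎

Put $G_\kappa(\Omega,\varphi)=\int_0^\kappa E_\mu(\Omega,\varphi)\,d\mu$ and $G_\kappa(\Omega)=\int_0^\kappa D_1(\Omega,\mu)\,d\mu=\frac12D_2(\Omega,\kappa)$. For $\kappa<\kappa'\le1$ and $C=C(d,\kappa,\kappa')$,
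$$N_\Omega(\kappa)\le C\big(|\Omega|+G_{\kappa'}(\Omega)\big),\qquad |G_\kappa(\Omega,\varphi)|\le G_\kappa(\Omega)+C\|I_\varphi\|_\infty\big(|\Omega|+G_{\kappa'}(\Omega)\big).\tag{7}$$
The first bound follows from $(\kappa'-\kappa)^2N_\Omega(\kappa)\le\operatorname{Tr}(H_\Omega-\kappa')_-^2$. The second follows from Lemma 7(a), applied to $\varphi$ and to $1-\varphi$.

## 4. Surgery

Let $X$ be either $\emptyset$ or $\mathbb R^d$. We want to replace part of $\Omega$ by $X$, at a cost that is small where $\Omega$ is already close to $X$ in measure. We begin with a wall made of cubes.

**Lemma 8.** *Let $0<\kappa_1<\kappa_2\le1$, $T\ge10$ and $0<24\eta\le\kappa_2-\kappa_1$. Let $\Omega\in\mathcal O$ satisfy $N_\Omega(\kappa_2)<\infty$, and put $m=\sum_{\mu_k<\kappa_2}(u_k^2+|\nabla u_k|^2)$. Let $\Sigma$ be a union of $n$ closed cubes of the lattice $T\mathbb Z^d$, and let $\Sigma^*$ be its open $1$-neighbourhood. There is a set $\Omega_\Sigma\in\mathcal O$ with the following properties.*

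(i) *It equals $\Omega$ outside $\Sigma^*$, and equals $X$ on $\{\operatorname{dist}(\cdot,\Sigma^c)\ge1\}$. Whether $x\in\Omega_\Sigma$ depends on $\Sigma$ only through its cubes within distance $1$ of $x$.*

(ii) *For $\mu\le\kappa_1$,*
$$D_1(\Omega_\Sigma,\mu)\le D_1(\Omega,\mu)+12\eta\int_{\Sigma^*}m+6dn+C_{T,\eta}\,|\Sigma\cap(\Omega\triangle X)|.$$

*Proof.* If $X=\mathbb R^d$, we take $\Omega_\Sigma=\Omega\cup\operatorname{int}\Sigma$ for both boundary conditions. In every case, (i) will be clear from the definition. The change of volume will raise $D_1$ by at most $C|\Sigma\cap(\Omega\triangle X)|$, so we only compare traces.

**Dirichlet.** If $X=\mathbb R^d$, the trace increases by domain monotonicity.

If $X=\emptyset$, let $\Omega_\Sigma=\Omega\cap\{\operatorname{dist}(\cdot,\Sigma^c)<1\}$ and $\theta=(1-2\operatorname{dist}(\cdot,\Sigma^c))_+$. Use the $\theta u_k$ as trial functions on $\Omega_\Sigma$. By (5), (6) and Lemma 7(d), the trace decreases by at most $5\int_\Sigma\rho_\Omega^\mu\le C|\Sigma\cap\Omega|$.

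**Neumann.** Let $v[w]=\int_{\Omega\cap\Sigma^*}(|\nabla w|^2+|w|^2)$. We will construct a linear map $u\mapsto w$ from $H^1(\Omega_\Sigma)$ to $H^1(\Omega)$ that is a contraction in $L^2$, and an operator $M\ge0$, such that
$$q_{\Omega_\Sigma}[u]\ge q_\Omega[w]-6\eta\,v[w]-\langle u,Mu\rangle,\qquad\operatorname{Tr}M\le6dn+C_{T,\eta}|\Sigma\cap(\Omega\triangle X)|.\tag{8}$$

First we check that (8) implies (ii). Let $\Pi=1_{[0,\kappa_2)}(H_\Omega)$. We have $v[w]\le2v[\Pi w]+2\|(1-\Pi)w\|_{H^1}^2$ and $(1-12\eta)\kappa_2\ge\mu+12\eta$. Hence
$$q_\Omega[w]-6\eta\, v[w]\ge q_\Omega[\Pi w]-12\eta\, v[\Pi w].$$
The images $w_i$ of a finite orthonormal family $u^{(i)}$ satisfy $\sum|w_i\rangle\langle w_i|\le1$. Thus
$$-\sum_iq_{\Omega_\Sigma}[u^{(i)}]\le\operatorname{Tr}(H_\Omega-\mu)_-+12\eta\int_{\Sigma^*}m+\operatorname{Tr}M .$$
Taking the supremum over such families gives (ii).

To prove (8), we use the following fact. Let $S$ be a bounded Lipschitz domain and let $\eta'>0$. For each measurable $Z\subset S$ there is an operator $M_Z\ge0$ with
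$$\int_Z|u|^2\le\eta'\|u\|_{H^1(S)}^2+\langle u,M_Zu\rangle,\qquad\operatorname{Tr}M_Z\le C_{S,\eta'}|Z|.\tag{9}$$
If $|Z|$ is below a threshold depending on $S$ and $\eta'$, the Hölder and Sobolev inequalities allow $M_Z=0$. Otherwise, take the Neumann spectral projection of $S$ for $[0,1/\eta')$.

*The case $X=\mathbb R^d$.* Let $w=u|_\Omega$ and $Z=\Omega_\Sigma\setminus\Omega$. Summing (9) over the cubes gives
$$\int_Z|u|^2\le\eta\int_Z(|\nabla u|^2+|u|^2)+\eta\, v[w]+\langle u,M_0u\rangle,\qquad \operatorname{Tr}M_0\le C_{T,\eta}|Z|.$$
Therefore $\int_Z(|\nabla u|^2-|u|^2)\ge-2\eta\, v[w]-2\langle u,M_0u\rangle$, which proves (8).

*The case $X=\emptyset$.* Simply deleting $\Sigma$ could create many small components, each with a zero eigenvalue. We prevent this by covering $\partial\Sigma$ with thin plates that have only one low eigenvalue each.

The boundary $\partial\Sigma$ is a union of at most $2dn$ faces. For each face $\Gamma$, use coordinates $(y,t)\in\mathbb R^{d-1}\times\mathbb R$ with origin at its centre and $\Gamma\subset\{t=0\}$. For $s>0$ and $0<\beta\le\frac12$, put
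$$S_\Gamma=\{(y,t):\operatorname{dist}(y,\Gamma)<\tfrac12,\ |t|<\beta g(y)\},\qquad g(y)=e^{-|y|^2/(2s)}.$$
The substitution $t=\beta g(y)t'$ turns Lebesgue measure into the product measure $\beta g(y)\,dy\,dt'$. On a convex set, the weight $g$ satisfies the Poincaré inequality with constant $s$ [BL]. On $(-1,1)$ the Poincaré constant is at most $1$. Tensorizing, and writing $\bar u$ for the mean, we obtain
$$\int_{S_\Gamma}|u-\bar u|^2\le\big(s(1+\beta\|\nabla g\|_\infty)^2+\beta^2\big)\int_{S_\Gamma}|\nabla u|^2 .$$

Let $S=\bigcup_\Gamma S_\Gamma$ and $\Omega_\Sigma=(\Omega\setminus\Sigma)\cup S$, and write $Y=\int_S|\nabla u|^2$. The overlap of the plates is bounded in terms of $d$. Choosing first $s$ and then $\beta$ small, we get
$$\int_S|u|^2\le\eta Y+\langle u,M_1u\rangle,\qquad\operatorname{Tr}M_1\le2dn .$$

The set $S$ contains the $2h$-neighbourhood of $\partial\Sigma$ for some $h=h(T,\eta)>0$. Hence
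$$w=\big(1-\operatorname{dist}(\cdot,\Sigma^c)/h\big)_+\,u$$
defines an element of $H^1(\Omega)$. Let $Z=S\cap\Sigma\cap\Omega$. Summing (9) over the plates, with $\eta'$ sufficiently small, gives
$$\eta^{-1}h^{-2}\int_Z|u|^2\le\eta\Big(Y+\int_S|u|^2\Big)+\langle u,M_2u\rangle\le2\eta Y+r.$$
Here $\operatorname{Tr}M_2\le C_{T,\eta}|Z|$ and $r=\langle u,(M_1+M_2)u\rangle$. Consequently
$$Y_w:=\int_{S\cap\Omega}|\nabla w|^2\le(1+\eta)Y+2\eta^{-1}h^{-2}\int_Z|u|^2\le(1+5\eta)Y+2r.$$
Outside $S$, the integrands of $q_{\Omega_\Sigma}[u]$ and $q_\Omega[w]$ coincide. Therefore
$$q_{\Omega_\Sigma}[u]-q_\Omega[w]\ge(1-\eta)Y-r-Y_w\ge-6\eta Y_w-3r .$$
This is (8) with $M=3(M_1+M_2)$. ∎

Let $\Theta(t)$ equal $0$ for $t\le0$, $\sin^2(\pi t/2)$ for $0\le t\le1$, and $1$ for $t\ge1$.

**Proposition 9 (surgery).** *Given $0<\kappa<\kappa'<1$ and $\varepsilon>0$, there is a constant $C_\varepsilon=C(d,\kappa,\kappa',\varepsilon)$ with the following property.*

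*Let $\Omega\in\mathcal O$ satisfy $G_{\kappa'}(\Omega)<\infty$, and let $\ell\ge C_\varepsilon$. Let $\delta:\mathbb R^d\to\mathbb R$ be $1$-Lipschitz, with $W=\{|\delta|\le2\ell\}$ bounded. If $X=\mathbb R^d$, assume also that $\{\delta\le0\}$ is bounded. For a nonempty compact set $K\subset W$, put*
$$\varphi_0=\Theta(\delta/\ell-1),\qquad\varphi_K=\Theta\big(2-\operatorname{dist}(\cdot,K)/\ell\big),\qquad \mathcal C_K=\varepsilon\,|W|/\ell+C_\varepsilon\mathcal R_K,$$
$$\mathcal R_K=\ell^{-1}\big|(\Omega\triangle X)\cap\{|\delta|<\ell,\ \varphi_K=1\}\big|+\ell^{-1}G_{\kappa'}(\Omega)+\ell^{-2}|\Omega|.$$
*Given $K$, there is $\Omega'\in\mathcal O$ with $N_{\Omega'}(\kappa)<\infty$, equal to $\Omega$ on $\{\delta\ge\ell\}$ and to $X$ on $\{\delta\le-\ell\}$, such that for all $\mu\le\kappa$,*
$$|D_1(\Omega',\mu)-E_\mu(\Omega,\varphi_0)|\le E_\mu(\Omega,\varphi_W)+\mathcal C_W.\tag{10}$$
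*If $X=\emptyset$, then also*
$$|E_\mu(\Omega',\psi)-E_\mu(\Omega,\psi\varphi_0)|\le E_\mu(\Omega,\varphi_K)+\mathcal C_K\tag{11}$$
*for every cutoff $\psi$ with $I_\psi\le10\ell^{-2}$ and $W\cap\operatorname{supp}\psi\subset K$.*

*Proof.* Fix equally spaced levels $\kappa<\kappa_1<\kappa_2<\kappa_3<\kappa'$. Let $T$ be large, let $\eta=T^{-2}$, and let $\ell$ be large in terms of $T$. Constants $C$ do not depend on $T$. Call an error *negligible* if it is at most $CT^{-1}|W|/\ell+C_T\mathcal R_K$. At the end we take $T\ge C/\varepsilon$.

*Step 1: a bound for $m$.* Let $\varphi=\Theta(2-|\delta|/\ell)$. By the IMS formula,
$$\int_{|\delta|<\ell}m\le\sum_{\mu_k<\kappa_2}\|\sqrt\varphi\,u_k\|_{H^1(\Omega)}^2\le2\int\varphi\,\rho_\Omega^{\kappa_2}+C\ell^{-2}N_\Omega(\kappa_2).$$
Since $\rho_\Omega^{\kappa_2}\le C\int_0^{\kappa_3}e_\Omega^\mu\, d\mu$, the integral on the right is at most $C(|W|+|G_{\kappa_3}(\Omega,\varphi)|)$. By (7),
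$$\int_{|\delta|<\ell}m\le C\big(|W|+G_{\kappa'}(\Omega)+\ell^{-2}|\Omega|\big).$$

*Step 2: choice of the wall.* For $|t|<\ell/2$, let $\Sigma_t$ be the union of the lattice cubes that meet $\{|\delta-t|\le3T\}$. On $\Sigma_t^*$ we have $|\delta-t|\le CT$. By Fubini's theorem and Markov's inequality, we can fix $t$ so that $\Sigma=\Sigma_t$ satisfies
$$\int_{\Sigma^*}g\le\frac{CT}\ell\int_{|\delta|<\ell}g$$
for the four functions $g=1$, $m$, $1_{\Omega\triangle X}$ and $1_{(\Omega\triangle X)\cap\{\varphi_K=1\}}$. The quantities $T^{-2}|\Sigma|$, $\eta\int_{\Sigma^*}m$ and the number of cubes $T^{-d}|\Sigma|$ are then negligible.

Let $\Sigma_K$ consist of the cubes of $\Sigma$ within distance $3$ of $K$. Put $\Omega_1=\Omega_\Sigma$ and $\Omega_2=\Omega_{\Sigma_K}$. These two sets agree within distance $2$ of $K$. Write $\preceq$ and $\simeq$ for relations that hold up to negligible errors. Lemma 8 gives
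$$D_1(\Omega_2,\mu)\preceq D_1(\Omega,\mu),\qquad|\Omega_i|+N_{\Omega_i}(\kappa)\le C_T\big(|\Omega|+G_{\kappa'}(\Omega)+|W|\big)\quad(i=1,2).\tag{12}$$
The second bound uses the lemma at $\mu=\kappa_1$.

The set $\Omega_1$ equals $X$ on $\{|\delta-t|\le2T\}$. Define
$$\Omega'=\big(\Omega_1\cap\{\delta>t-2T\}\big)\cup\big(X\cap\{\delta<t+2T\}\big),\qquad\zeta=\Theta\big((\delta-t)/T\big).$$

*Step 3: comparison.* We prove (10) and (11) together. For (10), read $\psi=1$ and $K=W$ below, so that $\Omega_2=\Omega_1$. Our choice of $t$ covers both cases.

If $X=\emptyset$, then $\Omega'$ is a union of components of $\Omega_1$, and $\zeta=1_{\Omega'}$ on $\Omega_1$. Hence $E_\mu(\Omega',\psi)=E_\mu(\Omega_1,\psi\zeta)$.

If $X=\mathbb R^d$, then $\Omega'$ is the set of Lemma 8 for the cubes meeting $\{\delta\le t+3T\}$. Hence $N_{\Omega'}(\kappa)<\infty$. Apply Lemma 7(c) to $\zeta$ and Lemma 7(b) to $1-\zeta$. By Lemma 7(d), the errors are at most $CT^{-2}|\Sigma|$. Thus $E_\mu(\Omega',1)\simeq E_\mu(\Omega_1,\zeta)$.

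Now write $\psi\zeta=\psi\varphi_0+\varphi_1$, where $\varphi_1=\psi\zeta(1-\varphi_0)$ is supported in $K$. Each of the cutoffs $\psi\varphi_0$, $\varphi_1$, $\varphi_K(1-\varphi_1)$ and $1-\varphi_K$ satisfies
$$I\le C\ell^{-2}+CT^{-2}\,1_{K\cap\{t\le\delta\le t+T\}}.$$
The last term is absent for the first and the fourth cutoff. Where it is nonzero, $\Omega_1$ and $\Omega_2$ equal $X$ in a unit ball. By (7), (12) and Lemma 7(d), all errors $J$ below are therefore negligible.

Lemma 7(c) gives
$$E_\mu(\Omega',\psi)\simeq E_\mu(\Omega,\psi\varphi_0)+E_\mu(\Omega_2,\varphi_1).$$
Since $\varphi_K-\varphi_1=\varphi_K(1-\varphi_1)$, Lemma 7(a), Lemma 7(c) and (12) give
$$0\preceq E_\mu(\Omega_2,\varphi_1)\preceq E_\mu(\Omega_2,\varphi_K)=D_1(\Omega_2,\mu)-E_\mu(\Omega_2,1-\varphi_K)\preceq E_\mu(\Omega,\varphi_K).$$
This proves (10) and (11). ∎

## 5. Proof of Theorem 2

Fix $\gamma>\gamma_*$. Let $p(v)=\operatorname{Per}(B)\,v^{1-1/d}$ be the perimeter of a ball of volume $v$, and put
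$$\mathcal D(v)=\inf_{|\Omega|=v}D_\gamma(\Omega,1),\qquad\underline\sigma=\liminf_{v\to\infty}\frac{\mathcal D(v)}{p(v)},\qquad\overline\sigma=\limsup_{v\to\infty}\frac{\mathcal D(v)}{p(v)}.$$
By lattice point counting, a cube $Q$ satisfies
$$|D_\gamma(Q,1)|\le C\big(1+|Q|^{1-1/d}\big).\tag{13}$$
By Theorem 1 we may choose $\gamma'\in(\gamma_*,\min(\gamma,1))$. For $\frac12\le\kappa<1$, Lemma 5 and (1) give
$$c\,\mathcal P(\Omega)\le G_\kappa(\Omega)\le C\int_0^\kappa D_{\gamma'}(\Omega,\mu)\,d\mu\le C_\kappa D_\gamma(\Omega,1).\tag{14}$$
By (3), (13) and (14), we have $0<\underline\sigma\le\overline\sigma<\infty$.

The main step is the following lower bound. Note that the perimeter is multiplied by the *upper* limit $\overline\sigma$.

**Proposition 10.** *Let $R_j\to\infty$ and $|\Omega_j|=R_j^d$, and suppose that $R_j^{1-d}D_\gamma(\Omega_j,1)\to D_\infty<\infty$. Suppose also that $R_j^{-1}\Omega_j\to A$ locally in measure. Then $A$ has finite perimeter and*
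$$D_\infty\ge\overline\sigma\operatorname{Per}(A)+\underline\sigma\,p(1-|A|).$$

By (2) and (14), the sets $A_j=R_j^{-1}\Omega_j$ satisfy
$$|A_j\triangle(A_j+y)|\le C\big(|y|+R_j^{-1}\big).\tag{15}$$
Hence $|A\triangle(A+y)|\le C|y|$, so $A$ has finite perimeter.

Write $\mathcal H=\mathcal H^{d-1}$. For a measurable set $S$, let $S^0$ and $S^1$ be its points of density $0$ and $1$. We use the following standard facts [AFP, Theorems 2.22, 3.59 and 3.61].

- The sets $A^0$, $A^1$ and the reduced boundary $\partial^*A$ cover $\mathbb R^d$ up to an $\mathcal H$-null set. Moreover, $|\nabla1_A|=\mathcal H|_{\partial^*A}$.
- For $x\in\partial^*A$, the sets $(A-x)/r$ converge locally in measure to a half-space $\mathbb H_x$ as $r\to0$.
- Let $\nu$ be a finite signed measure, with density $\tau$ with respect to $\mathcal H|_{\partial^*A}$. For $\mathcal H$-a.e. $x\in\partial^*A$ and all $\varphi\in C_c(\mathbb R^d)$,
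$$r^{1-d}\int\varphi\Big(\frac{y-x}r\Big)d\nu(y)\to\tau(x)\int_{\partial\mathbb H_x}\varphi\,d\mathcal H.\tag{16}$$

### 5.1. Smoothing and limit measures

Fix $0<\alpha<\frac12$. Choose $\gamma'>\gamma_*$ with $\beta=\gamma-\gamma'\in(0,1)$, and let $C_\beta=\int_0^1((1-u)^{\beta-1}-1)\,du/u$. Since $1/s$ is not integrable at $0$, there is a probability density $h\in C_c^\infty(0,\alpha)$ with $h(s)\le\alpha/(C_\beta s)$. For all $x>0$,
$$\int_0^xh(s)(x-s)^{\beta-1}ds\le x^{\beta-1}+\int_0^xh(s)\big[(x-s)^{\beta-1}-x^{\beta-1}\big]ds\le(1+\alpha)x^{\beta-1}.$$
Since $D_{\gamma'}\ge0$, it follows from (1) that
$$0\le F(\Omega):=\int h(s)\,D_\gamma(\Omega,1-s)\,ds\le(1+\alpha)D_\gamma(\Omega,1).\tag{17}$$

The function $f(t)=\int h(s)(1-s-t)_+^\gamma ds$ is smooth, and it vanishes for $t\ge\kappa$ for some $\kappa\in(\frac12,1)$. Define
$$F(\Omega,\varphi)=\int_0^\kappa f''(\mu)E_\mu(\Omega,\varphi)\,d\mu .$$
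For $t\ge0$ we have $f(t)=\int_0^\kappa f''(\mu)(\mu-t)_+d\mu$. Hence $F(\Omega,1)=F(\Omega)$ whenever $N_\Omega(\kappa)<\infty$.

Write $G=G_\kappa$ and fix $\kappa<\kappa'<\kappa''<1$. From now on, constants may depend on $\alpha$ unless stated otherwise. Integrating (11) in $\mu$ gives
$$|F(\Omega',\psi)-F(\Omega,\psi\varphi_0)|+|G(\Omega',\psi)-G(\Omega,\psi\varphi_0)|\le C\big(G(\Omega,\varphi_K)+\mathcal C_K\big).\tag{18}$$
By (10), this holds for both choices of $X$ when $\psi=1$ and $K=W$.

We use Proposition 9 in two ways.

- To *cut* means to apply it to $\Omega_j$ with $X=\emptyset$ and levels $(\kappa',\kappa'')$, where $\delta$, $\ell$ and $K$ are the $R_j$-dilates of fixed data. By (7), (10) and (14), the result satisfies $|\Omega'|=O(R_j^d)$ and $G_{\kappa'}(\Omega')=O(R_j^{d-1})$.
- To *fill* means to apply it with $X=\mathbb R^d$ and levels $(\kappa,\kappa')$.

For a bounded weight $w\ge0$, consider the linear functionals
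$$\mathcal L_j(\varphi)=R_j^{1-d}\int_0^\kappa w(\mu)\,E_\mu\big(\Omega_j,\varphi(\cdot/R_j)\big)\,d\mu.$$
By (14), $\mathcal L_j(1)\le C$. By Lemma 7(a) and (7), $\mathcal L_j(\varphi)\ge-C_\varphi/R_j$ for every cutoff $\varphi$. If $\varphi\not\equiv0$ is bounded and Lipschitz, then both functions $\frac12\pm\varphi/(4\|\varphi\|_\infty)$ are cutoffs. Hence $\limsup_j|\mathcal L_j(\varphi)|\le C\|\varphi\|_\infty$.

Apply this with $w=1$, $(f'')_+$ and $(f'')_-$. A diagonal argument gives a subsequence and finite signed measures $\nu_F,\nu_G$ such that
$$R_j^{1-d}F\big(\Omega_j,\varphi(\cdot/R_j)\big)\to\int\varphi\,d\nu_F,\qquad R_j^{1-d}G\big(\Omega_j,\varphi(\cdot/R_j)\big)\to\int\varphi\,d\nu_G$$
for all compactly supported Lipschitz $\varphi$.

### 5.2. Away from the boundary of $A$

Call a bounded open set $V$ *admissible* if $\partial V$ is smooth and is a null set for $|\nu_F|+|\nu_G|$.

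**Lemma 11.** *For admissible $V$ and $\varepsilon>0$, with constants independent of $V$,*
$$\nu_F(V)\ge-C\varepsilon\,\mathcal H(\partial V)-C_\varepsilon\mathcal H(\partial V\setminus A^1),\tag{19}$$
$$(1+\alpha)D_\infty\ge\nu_F(V)+(1-\alpha)^{\gamma+d}\underline\sigma\,p(1-|A|)-C\varepsilon\,\mathcal H(\partial V)-C_\varepsilon\mathcal H(\partial V\setminus A^0).\tag{20}$$

*Proof.* For small $b$, every $x$ within distance $2b$ of $\partial V$ satisfies $\mathcal H(\partial V\cap B_{3b}(x))\ge c_db^{d-1}$. For any measurable $S$, Fubini's theorem and Fatou's lemma then give
$$\limsup_{b\to0}\frac{|S\cap\{\operatorname{dist}(\cdot,\partial V)\le2b\}|}b\le C\limsup_{b\to0}\int_{\partial V}\frac{|S\cap B_{3b}(y)|}{b^d}\,d\mathcal H(y)\le C\,\mathcal H(\partial V\setminus S^0).\tag{21}$$

*Proof of (20).* Cut with $\ell=bR_j$, taking for $\delta$ the signed distance to $R_j\partial V$, positive outside $R_jV$. The result satisfies $\liminf_j R_j^{-d}|\Omega'|\ge1-|A|$. By scaling and the definition of $F$,
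$$\liminf_j R_j^{1-d}F(\Omega')\ge(1-\alpha)^{\gamma+d}\underline\sigma\,p(1-|A|).$$
On the other hand, (18) gives
$$F(\Omega')\le F(\Omega_j)-F(\Omega_j,1-\varphi_0)+C\big(G(\Omega_j,\varphi_W)+\mathcal C_W\big).$$
Divide by $R_j^{d-1}$, let $j\to\infty$, and then let $b\to0$. Off $\partial V$, the rescaled functions $1-\varphi_0$ and $\varphi_W$ tend to $1_V$ and $0$. Now (17), and (21) with $S=\mathbb R^d$ and $S=A$, give (20).

*Proof of (19).* The idea is to place many copies of $\Omega_j\cap R_jV$ inside a solid cube and use $F\ge0$.

Cut with $\ell=R_j$ and $\delta=2R_j-\operatorname{dist}(\cdot,R_jV)$. The result $\omega$ equals $\Omega_j$ within distance $R_j$ of $R_jV$. It lies in $R_jQ$, where $Q$ is an open cube containing the $3$-neighbourhood of $V$.

Assemble $n^d$ translates of $R_jQ$ into a large open cube, and let $\widetilde\Omega$ be the union of the corresponding translates of $\omega$. Let $O$ be the large cube with the translates of $R_j\overline V$ removed. Fill $\widetilde\Omega$ with $\ell=bR_j$, where $b<1/5$, taking for $\delta$ the signed distance to $\partial O$, negative in $O$. By (17) and (18),
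$$0\le F(\widetilde\Omega,\varphi_0)+C\big(G(\widetilde\Omega,\varphi_W)+\mathcal C_W\big).$$
The functionals $F$, $G$ and $G_{\kappa'}$ are additive over disjoint open sets. For fixed $j$, the outer layer of cells and the exterior contribute $O(n^{d-1})$. All other cells contribute equally. Dividing by $n^d$ and letting $n\to\infty$ therefore gives the same inequality for a single inner cell.

In that cell, $\varphi_0$ and $\varphi_W$ are supported within distance $4bR_j$ of $R_jV$. By Lemma 7(c) and (7), we may replace $\omega$ by $\Omega_j$ in the terms $F$ and $G$, with error $O(R_j^{d-2})$. Divide by $R_j^{d-1}$, let $j\to\infty$, and then let $b\to0$. This time the rescaled $\varphi_0$ tends to $1_V$. Using (21) with $S=\mathbb R^d$ and $S=A^c$, we obtain (19). ∎

A consequence of (19) is that
$$\nu_F(Z)\ge0\quad\text{for every Borel set }Z\text{ with }\mathcal H(Z)=0.\tag{22}$$
By inner regularity, it is enough to consider compact $Z$. Cover $Z$ by finitely many balls centred on $Z$, with $\sum r_i^{d-1}$ small. Summing bump functions gives a smooth $g\ge0$ with $g\ge1$ on $Z$, supported close to $Z$, and with $\int|\nabla g|$ small. By the coarea formula and Sard's theorem, some set $V=\{g>t\}\supset Z$ is admissible and has small perimeter. Now (22) follows from (19).

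### 5.3. Transplanting a piece of boundary

Let $\tau$ be the density of $\nu_F$ with respect to $\mathcal H|_{\partial^*A}$.

**Lemma 12.** *The following holds for $\mathcal H$-a.e. $x_0\in\partial^*A$. Let $P$ be a bounded open convex polytope containing $0$, and let $\varepsilon'>0$. For large $\varrho$ there are open sets $U_\varrho$, equal to $\varrho P$ outside a neighbourhood of $\varrho\,\partial P$ whose width does not depend on $\varrho$, such that*
$$\limsup_{\varrho\to\infty}\varrho^{1-d}F(U_\varrho)\le(\tau(x_0)+\varepsilon')\operatorname{Per}(P).$$

*Proof.* Let $x_0$ be a point at which (16) holds for both $\nu_F$ and $\nu_G$. After a rigid motion, $x_0=0$ and $\mathbb H_{x_0}=\{x_d<0\}$. Constants may depend on the two densities at $x_0$.

Take $\varepsilon>0$, $0<a<1/100$ and $r>0$, and put $L=rR_j$ and $\ell=aL$. Write $o(1)$ for a quantity that vanishes when $j\to\infty$ and then $r\to0$, with $\varepsilon$ and $a$ fixed. Write $\Delta$ for any quantity of the form $C\varepsilon+C_\varepsilon a+o(1)$.

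*Step 1: cutting out a tile.* Write $x=(x',x_d)$. Cut with
$$\delta(x)=\min\big(L-|x'|_\infty,\ 20\ell-|x_d|\big),\qquad K=W\cap\{x_d\ge-16\ell\}.$$
Call the result $\omega$. It lies in the box $Q=\{|x'|_\infty<L+\ell,\ |x_d|<21\ell\}$. The cut along the bottom of the box is expensive, but it is excluded from $K$ and will be buried in Step 2.

Three geometric facts control the cost.

- $|W|\le C\ell L^{d-1}$.
- The part of $\{|\delta|<\ell,\ \varphi_K=1\}$ in $\{x_d<0\}$ satisfies $x_d\ge-17\ell$ and $\big||x'|_\infty-L\big|<\ell$. Its volume is at most $Ca\ell L^{d-1}$.
- On $\{x_d=0\}$, the support of $\varphi_K$ has area at most $CaL^{d-1}$.

By (16) and the convergence to a half-space, it follows that
$$G(\Omega_j,\varphi_K)+\mathcal C_K\le\Delta L^{d-1}.$$

Put $\psi_0=\Theta(x_d/\ell+9)$ and $\psi_1=\Theta(4-|x_d/\ell+10|)$. Both are supported in $\{x_d\ge-14\ell\}$. On $\{x_d=0\}$ they equal $1$ and $0$, respectively. Hence (18) and (16) give
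$$F(\omega,\psi_0)\le(\tau(x_0)+\Delta)(2L)^{d-1},\qquad G(\omega,\psi_1)\le\Delta L^{d-1}.\tag{23}$$
Since $\omega=\Omega_j$ on $\{\delta\ge\ell\}$, and since $G_{\kappa'}(\omega)=O(R_j^{d-1})$, we also have
$$\ell^{-1}\big|(Q\setminus\omega)\cap\{|x_d+10\ell|<\ell\}\big|+\ell^{-1}G_{\kappa'}(\omega)+\ell^{-2}|\omega|\le(Ca+o(1))L^{d-1}.\tag{24}$$

*Step 2: coating the polytope.* Write $P=\bigcap_i\{x\cdot n_i<c_i\}$ with unit vectors $n_i$, and put $\tilde\delta(x)=\max_i(x\cdot n_i-\varrho c_i)$. Keep all other parameters fixed and let $\varrho$ be large.

Tile each facet of $\varrho P$, away from a margin of fixed width, with disjoint rigid copies of $Q$. Position them so that $\tilde\delta=x_d+10\ell$ in the coordinates of each copy. The number $n$ of copies satisfies
$$n(2L+2\ell)^{d-1}=\varrho^{d-1}\operatorname{Per}(P)+O(\varrho^{d-2}).$$
They cover $\{|\tilde\delta|\le2\ell\}$ up to a set of volume $O(\varrho^{d-2})$.

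Let $\widetilde\Omega$ be the union of the corresponding copies of $\omega$. Fill it, using $\tilde\delta$ and the same $\ell$, and call the result $U_\varrho$. On each copy of $Q$, the new functions $\varphi_0$ and $\varphi_W$ are exactly $\psi_0$ and $\psi_1$. By (24), the new cost satisfies $\mathcal C_W\le n\Delta L^{d-1}+O(\varrho^{d-2})$. Thus (18) and (23) give
$$F(U_\varrho)\le n(\tau(x_0)+\Delta)(2L)^{d-1}+O(\varrho^{d-2}),$$
where $\Delta$ does not depend on $\varrho$. Choose $\varepsilon$ small, then $a$, then $r$, and finally $j$ large. ∎

We deduce that
$$\tau\ge\tau_\alpha:=(1-\alpha)^\gamma\big(\overline\sigma-C_0\alpha^{1-1/d}\big)\quad\mathcal H\text{-a.e. on }\partial^*A,\tag{25}$$
with $C_0$ independent of $\alpha$.

Given a large $v$, choose $\varrho$ with $|\varrho P|=v$, so that $|U_\varrho|/v\to1$. Choose $s\in\operatorname{supp}h$ with $D_\gamma(U_\varrho,1-s)\le F(U_\varrho)$. For large $v$, the bounded set $\sqrt{1-s}\,U_\varrho$ has volume between $(1-d\alpha)v$ and $v$. Add a distant cube to restore the volume $v$. By (1) and (13),
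$$\mathcal D(v)\le(1-\alpha)^{-\gamma}F(U_\varrho)+C(d,\gamma)\big(1+(\alpha v)^{1-1/d}\big).$$
Divide by $p(v)$ and take the upper limit as $v\to\infty$. Then let $\varepsilon'\to0$ and let $P$ tend to a ball. This proves (25).

### 5.4. Proof of Proposition 10

If $|A|=0$, the claim is the definition of $\underline\sigma$, so assume $|A|>0$. Let $g_r=1_A*\phi_r$, where $\phi_r\ge0$ is a standard radial mollifier supported in $B_r(0)$. Then $g_r$ vanishes at infinity and $\int|\nabla g_r|\le\operatorname{Per}(A)$. As $r\to0$, the function $g_r$ tends to $0$, $1$ and $\frac12$ on $A^0$, $A^1$ and $\partial^*A$, respectively.

Let $S_r=(\{g_r>\frac23\}\setminus A^1)\cup(\{g_r<\frac13\}\setminus A^0)$. The mollification of a half-space is at least $\frac12$ inside it and at most $\frac12$ outside it. Blowing up therefore shows that $r^{-d}|S_r\cap B_r(y)|\to0$ for every $y\in\partial^*A$. By dominated convergence,
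$$\int_{S_r}|\nabla g_r|\le C\int_{\partial^*A}r^{-d}|S_r\cap B_r(y)|\,d\mathcal H(y)\to0.$$
By the coarea formula and Sard's theorem, there are admissible superlevel sets $V_r^-\subset V_r^+$ of $g_r$, at levels in $(\frac23,\frac56)$ and $(\frac16,\frac13)$, such that
$$\mathcal H(\partial V_r^\pm)\le C\operatorname{Per}(A),\qquad\mathcal H(\partial V_r^-\setminus A^1)+\mathcal H(\partial V_r^+\setminus A^0)\to0.$$

Since $\varepsilon$ is arbitrary in (19), we have $\liminf_{r\to0}\nu_F(V_r^-)\ge0$. The indicator of $V_r^+\setminus V_r^-$ tends to $1$ on $\partial^*A$ and to $0$ on $A^0\cup A^1$. Using (22) twice, and then (25),
$$\liminf_{r\to0}\nu_F(V_r^+\setminus V_r^-)\ge\nu_F(\partial^*A)\ge\int_{\partial^*A}\tau\,d\mathcal H\ge\tau_\alpha\operatorname{Per}(A).$$
Apply (20) to $V_r^+$, let $r\to0$, and then let $\varepsilon\to0$. We obtain
$$(1+\alpha)D_\infty\ge\tau_\alpha\operatorname{Per}(A)+(1-\alpha)^{\gamma+d}\underline\sigma\,p(1-|A|).$$
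Letting $\alpha\to0$ completes the proof. ∎

### 5.5. Conclusion

**Parts (a) and (b).** Take any sequence with $|\Omega_j|=R_j^d\to\infty$ and $R_j^{1-d}D_\gamma(\Omega_j,1)\to\underline\sigma\,p(1)$. Such sequences exist by the definition of $\underline\sigma$. The sets $A_j=R_j^{-1}\Omega_j$ satisfy (15). For a small fixed $r$ and large $j$, it follows that
$$\int_{A_j}|A_j\cap B_r(x)|\,dx=\int_{|y|<r}|A_j\cap(A_j+y)|\,dy\ge\tfrac12|B_r|.$$
After translations, we may therefore assume $|A_j\cap B_r(0)|\ge\frac12|B_r|$.

By (15) and the Kolmogorov–Riesz theorem, a subsequence converges locally in measure to a set $A$ with $0<|A|\le1$. Proposition 10 and the isoperimetric inequality give
$$\underline\sigma\,p(1)\ge\overline\sigma\operatorname{Per}(A)+\underline\sigma\,p(1-|A|)\ge\underline\sigma\big(p(|A|)+p(1-|A|)\big).$$
Since $p$ is strictly concave and $\underline\sigma>0$, this forces
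$$|A|=1,\qquad\overline\sigma=\underline\sigma=:\sigma,\qquad\operatorname{Per}(A)=p(1).$$
By the equality case of the isoperimetric inequality, $A$ is a ball up to a null set. Since $|A_j|=|A|$, the convergence in measure is global.

By scaling, $\overline\sigma=\underline\sigma$ is the expansion in (b). Consequently, every subsequence of an almost optimal sequence, dilated by $\sqrt{\lambda_j}$, is of the kind just considered. This proves (a). The bound $\sigma\le\frac14L_{\gamma,d-1}$ follows from the two-term asymptotics of [FL2], valid for $\gamma>0$:
$$D_\gamma(B,\lambda)=\big(\tfrac14L_{\gamma,d-1}\operatorname{Per}(B)+o(1)\big)\lambda^{\gamma+(d-1)/2}.$$

**Part (c).** Let $\gamma\ge3/2$ and $\tilde\gamma=\gamma+(d-1)/2$. For a bounded open set $U$, let $l_i(x')$ be the lengths of the intervals that form $\{t:(x',t)\in U\}$. The operator-valued Lieb–Thirring inequality of Laptev and Weidl [LW] yields the following Dirichlet bound; see [GLW]:
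$$\operatorname{Tr}(H_U-\lambda)_-^\gamma\le L_{\gamma,d-1}\int_{\mathbb R^{d-1}}\sum_i\sum_{k\ge1}\Big(\lambda-\frac{\pi^2k^2}{l_i(x')^2}\Big)_+^{\tilde\gamma}dx'.$$
We have $L_{\gamma,d}=L_{\gamma,d-1}L_{\tilde\gamma,1}$. The one-dimensional deficit
$$L_{\tilde\gamma,1}\,l\,\lambda^{\tilde\gamma+1/2}-\sum_{k\ge1}(\lambda-\pi^2k^2/l^2)_+^{\tilde\gamma}$$
is nonnegative. By the trapezoidal rule it tends to $\lambda^{\tilde\gamma}/2$ as $l\to\infty$.

Apply this to the sets $U_\varrho$ of Lemma 12, with $P=(-\frac12,\frac12)^{d-1}\times(-b,b)$. Over a base of area $(1-o(1))\varrho^{d-1}$, each vertical section contains an interval of length at least $b\varrho$. Hence
$$\liminf_{\varrho\to\infty}\varrho^{1-d}F(U_\varrho)\ge\tfrac12L_{\gamma,d-1}(1-\alpha)^{\tilde\gamma}.$$
As $b\to0$ we have $\operatorname{Per}(P)\to2$, so $\tau\ge\frac14L_{\gamma,d-1}(1-\alpha)^{\tilde\gamma}$ almost everywhere. Using this in place of (25), Proposition 10 holds with $\frac14L_{\gamma,d-1}$ in place of $\overline\sigma$. Applied to an almost optimal sequence, it gives $\sigma\ge\frac14L_{\gamma,d-1}$. ∎

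## 6. Eigenvalue sums and sharpness

*Proof of Corollary 3.* Let $g(\lambda)=k\lambda-L_{1,d}\lambda^{1+d/2}$. This function is maximal at the point $\Lambda$ given by $L_{0,d}\Lambda^{d/2}=k$. Moreover,
$$g(\Lambda)-g(\lambda)\ge c_\alpha\Lambda^{1+d/2}\qquad\text{if }|\lambda/\Lambda-1|\ge\alpha.\tag{26}$$
Let $\sigma$ be the constant of Theorem 2 for $\gamma=1$, and put $s_k=\sigma\operatorname{Per}(B)\Lambda^{(d+1)/2}$, which has order $k^{1+1/d}$. For $|\Omega|=1$,
$$S_k(\Omega)=\max_{\lambda\ge0}\big(k\lambda-\operatorname{Tr}(H_\Omega-\lambda)_-\big),$$
and the function being maximized is concave.

*Neumann.* Here $S_k(\Omega)=\max_\lambda(g(\lambda)-D_1(\Omega,\lambda))$. By Theorem 2(b), $\sup_\Omega S_k\ge g(\Lambda)-(1+o(1))s_k$. Let $\lambda^{(k)}$ attain the maximum for $\Omega_k$. Then
$$g(\Lambda)-g(\lambda^{(k)})+D_1(\Omega_k,\lambda^{(k)})\le(1+o(1))s_k.$$
By (26), $\lambda^{(k)}/\Lambda\to1$. Hence $\Omega_k$ is almost optimal at $\lambda^{(k)}$, and Theorem 2(a) applies.

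*Dirichlet.* Here $S_k(\Omega)=\max_\lambda(g(\lambda)+D_1(\Omega,\lambda))$. Lemmas 5 and 6 and scaling give
$$D_1(\Omega,\lambda)\le\big(1+C\sqrt{1-\lambda/\lambda'}\big)D_1(\Omega,\lambda')\qquad\text{for }\lambda\le\lambda'.$$
Take a competitor that is almost optimal at $(1+\alpha)\Lambda$. Its deficit is then at most $(1+C\sqrt\alpha+o(1))s_k$ on the interval $|\lambda/\Lambda-1|\le\alpha$. By (26) and concavity, for large $k$ the maximum is attained in that interval.

Since $\alpha$ is arbitrary, $\inf_\Omega S_k\le g(\Lambda)+(1+o(1))s_k$. On the other hand, $S_k(\Omega_k)\ge g(\Lambda)+D_1(\Omega_k,\Lambda)$. Thus $\Omega_k$ is almost optimal at $\Lambda$, and Theorem 2(a) applies. ∎

*Proof of Proposition 4.* Disjoint copies of $\omega$, together with one small cube, show that $\mathcal D(v)\le-cv$ for large $v$.

Suppose that translates of an almost optimal sequence $\Omega_j$ converge in measure, and let $U_j=\sqrt{\lambda_j}\,\Omega_j$. Continuity of translations in $L^1$ gives $\mathcal P(U_j)=o(|U_j|)$. By Lemma 6 and the monotonicity of the counting function,
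$$\liminf_j D_0(U_j,\mu)/|U_j|\ge0\qquad\text{for }0<\mu<1.$$
These ratios are uniformly bounded below, by Lemma 7(d) in the Dirichlet case and trivially in the Neumann case. Fatou's lemma and (1) give $\liminf_j D_\gamma(U_j,1)/|U_j|\ge0$. This contradicts almost optimality.

In the Dirichlet case with $0<\gamma<\gamma_*$, some $\Omega\in\mathcal O$ has $D_\gamma(\Omega,1)<0$. The eigenvalues of $\Omega\cap B_R(0)$ converge to those of $\Omega$, so this bounded set has negative deficit for large $R$. ∎

All our constructions preserve boundedness. Theorem 2 therefore also holds if $\mathcal O$ is replaced throughout, including in the definition of $\gamma_*$, by the class of bounded open sets. In that class, Proposition 4 shows that the threshold is sharp for both boundary conditions.
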